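# A short proof of the dry Ten Martini theorem for the extended Harper model, with the exact list of exceptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which spectral gaps of the non-self-dual extended Harper model are open, for every irrational frequency. A gap is open exactly when an explicit finite product is nonzero. This proves Han's dry Ten Martini theorem without its Diophantine hypothesis, except on an explicit null set of couplings, where we show that the statement is false. The proof uses no localization, no almost reducibility and no small-divisor estimates.

## 1. Introduction

Fix an irrational $\alpha$ and write $q=e^{i\pi\alpha}$, $e(x)=e^{2\pi ix}$. The extended Harper operator on $\ell^2(\mathbb Z)$ is

$$(H_{\lambda,\theta}u)_n=c(\theta+n\alpha)u_{n+1}+\overline{c(\theta+(n-1)\alpha)}\,u_{n-1}+2\cos 2\pi(\theta+n\alpha)\,u_n,$$

where $c(x)=\lambda_1e(-x-\tfrac\alpha2)+\lambda_2+\lambda_3e(x+\tfrac\alpha2)$. The couplings are real, with $\lambda_2\ge0$ and $\lambda_1+\lambda_3\ge0$. The non-self-dual regions are

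$$\mathrm I:\ 0<\max(\lambda_1+\lambda_3,\lambda_2)<1,\qquad \mathrm{II}:\ \max(\lambda_1+\lambda_3,1)<\lambda_2 .$$

Let $\Sigma$ be the spectrum and $N$ the integrated density of states. A *label* is a number $\nu=k\alpha+l\in(0,1)$ with $k,l\in\mathbb Z$. The gap $\nu$ is *open* if $N=\nu$ on a nonempty open interval, and *collapsed* otherwise.

**Theorem 1.** *Let $\alpha$ be irrational, let $\lambda$ lie in region I or II, and put $\lambda_*=\min(1,\lambda_2)$. Let $\nu=k\alpha+l$ be a label and $K=|k|$. The gap $\nu$ is open if and only if*

$$\prod_{j=1}^{K}\Big(\lambda_*-(-1)^l\big(\lambda_1q^{2j-1-K}+\lambda_3q^{K+1-2j}\big)\Big)\neq0. \tag{1}$$

**Corollary.** *For every irrational $\alpha$ and every $\lambda$ in region I or II, all gaps are open unless*

$$\lambda_1+\lambda_3=\lambda_*,\qquad\text{or}\qquad \lambda_1=\lambda_3\ \text{ and }\ 2\lambda_1|\cos\pi r\alpha|=\lambda_*\ \text{ for some integer } r\ge1. \tag{2}$$

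*If (2) holds, infinitely many gaps are collapsed.*

*Proof.* Put $r=2j-1-K$. The $j$th factor of (1) has imaginary part $\pm(\lambda_1-\lambda_3)\sin\pi r\alpha$, so it can vanish only under (2). Conversely, under (2) the product vanishes whenever $K$ is large and $k,l$ have certain prescribed parities. There are infinitely many such labels, because $k\alpha$ is dense modulo $2$ as $k$ runs through either parity class. ∎

### Relation to Han's theorem

Han [H, Theorem 1.1] states that all gaps are open in regions I and II when $\beta(\alpha)=0$. Here $\beta(\alpha)=\limsup q_n^{-1}\ln q_{n+1}$, with $q_n$ the continued fraction denominators of $\alpha$.

That statement needs the exception (2). For example, if $\lambda=(\frac12,2,\frac12)$ and $0<\alpha<1$, the gap $\nu=\alpha$ is collapsed. The Corollary proves Han's statement at every coupling where it is true and disproves it at the others.

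The discrepancy lies in [H, Theorem 2.7(B)], which excludes reducibility to $\pm I$. The usual justification, due to Puig [P], is that eigenvalues of the region I operator are simple. Condition (2) says exactly that the hopping of that operator vanishes at a phase with $2\theta\in\alpha\mathbb Z+\mathbb Z$. For instance, if $\lambda_1+\lambda_3=\lambda_2$ and $\theta=(1-\alpha)/2$, the operator splits into two mirror-image half-line operators, and every eigenvalue is double.

### Previous work

To my knowledge, Han's is the only earlier proof for this model. Following Avila and Jitomirskaya [AJ], it passes through almost localization, quantitative duality and almost reducibility.

For the almost Mathieu operator ($\lambda_1=\lambda_3=0$), partial results [CEY, P, AJ] were followed by the solution of Avila, You and Zhou [AYZ] at all noncritical couplings. See [LXZ, G] for extensions to Type I Schrödinger operators.

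The simplest almost Mathieu proof I know is that of Borgnia and Faust [BF], which also covers critical coupling. They take open gaps at small coupling from [HKS] and prove that the maximum of the Lyapunov exponent in a gap is monotone in the coupling. The plan of continuing gaps from small coupling goes back to Riedel [R]. Borgnia, Faust and Li [BFL] combine this monotonicity with almost reducibility for the unitary almost Mathieu operator, and also find collapsed gaps at singular couplings.

### What is new

We follow the plan of [R, BF]. In particular, Section 3 extends the monotonicity identity of [BF] and uses their continuation argument. Besides Theorem 1 itself, the new ingredients are:

1. a path of extended Harper operators along which monotonicity holds (Sections 2 and 3);
2. a direct proof of gap opening at the start of the path, which produces the product (1) (Section 4);
3. a sign invariant which forces collapse when the product vanishes (Section 5).

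### What is assumed

We use standard facts about Jacobi matrices with continuous coefficients and positive hopping over an irrational rotation; see [T, Chapters 4 and 5] and [M].

- $\Sigma=\operatorname{supp}dN$ for every phase. The function $N$ is continuous and is the limiting eigenvalue distribution at every phase.
- Sturm oscillation and the Thouless formula hold.
- $E\notin\Sigma$ if and only if the transfer cocycle is uniformly hyperbolic.

We also use the following general result, once, in Lemma 3.

**Avila's theorem** [A]. *Let $\alpha$ be irrational and $A:\mathbb R/\mathbb Z\to SL(2,\mathbb C)$ analytic. The Lyapunov exponent $L(y)$ of $(\alpha,A(\cdot+iy))$ is convex and piecewise affine in $y$, with slopes in $2\pi\mathbb Z$. If $L(0)>0$ and $L$ is affine near $0$, then $(\alpha,A)$ is uniformly hyperbolic.*

## 2. A normal form and a path

For $x\in\mathbb Z^2$ define the $\theta$-dependent unitary

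$$(W_xu)_n=e\big(x_1(\theta+n\alpha+x_2\alpha/2)\big)\,u_{n+x_2}.$$

Then

$$W_x^*=W_{-x},\qquad W_xW_y=q^{[x,y]}W_{x+y},\qquad [x,y]=x_2y_1-x_1y_2 .$$

The $C^*$-algebra $\mathcal A$ generated by these families has the trace $\tau(X)=\int_0^1\langle\delta_0,X_\theta\delta_0\rangle\,d\theta$, and $\tau(W_x)=\delta_{x,0}$. By Bessel's inequality, the coefficients $\hat X(x)=\tau(W_xX)$ are square summable.

With $T_x=W_x+W_{-x}$ we have

$$H_\lambda=\lambda_1T_{-1,1}+\lambda_2T_{0,1}+T_{1,0}+\lambda_3T_{1,1},\qquad \tau(f(H_\lambda))=\int f\,dN .$$

Let $\mathcal P$ be the open set of $\omega=(s,\mu,p)\in\mathbb R^3$ with $|p|<1$ and $|s|,|\mu|<1+p$. Equivalently, all roots of $X^2+sX+p$ and $X^2+\mu X+p$ lie in the open unit disc. For $\omega\in\mathcal P$ put

$$H(\omega)=T_{-1,1}+sT_{0,1}+\mu T_{1,0}+pT_{1,1},\qquad C(z)=1+sz+pz^2=(1+\xi z)(1+\eta z).$$

A diagonal unitary conjugates $H(\omega)$ to the Jacobi matrix

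$$(Ju)_n=a_nu_{n+1}+a_{n-1}u_{n-1}+2\mu\cos2\pi(\theta+n\alpha)\,u_n, \tag{3}$$

where $a_n=a(\theta+n\alpha+\alpha/2)$ and $a(x)=|C(e(x))|>0$.

From now on, fix a label $\nu=k\alpha+l$ and put $K=|k|\ge1$.

**Theorem 2.** *For $\omega\in\mathcal P$, the gap $\nu$ of $H(\omega)$ is open if and only if*

$$\Gamma(\omega):=\prod_{j=1}^{K}\Big(\mu-(-1)^l\big(\xi q^{2j-1-K}+\eta q^{K+1-2j}\big)\Big)\ne0 .$$

The substitution $j\mapsto K+1-j$ shows that $\Gamma$ is symmetric in $\xi,\eta$, and hence real.

*Theorem 2 implies Theorem 1.* The rotation $(x_1,x_2)\mapsto(-x_2,x_1)$ preserves $[\cdot,\cdot]$, hence all moments $\tau(H_\lambda^n)$, hence $N$. This is Aubry duality. It exchanges the coefficients of $T_{0,1}$ and $T_{1,0}$. It also exchanges $\lambda_1$ and $\lambda_3$, which does not affect (1). So in both regions it suffices to consider

$$\lambda_1T_{-1,1}+\lambda^*T_{0,1}+\lambda_*T_{1,0}+\lambda_3T_{1,1},\qquad \lambda^*=\max(1,\lambda_2)>\max(\lambda_*,\lambda_1+\lambda_3).$$

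The polynomial $X^2-\lambda^*X+\lambda_1\lambda_3$ has distinct real roots with positive sum. Let $\rho$ be the larger root, and set $(\xi,\eta,\mu)=(\lambda_1,\lambda_3,\lambda_*)/\rho$. Then $|p|<1$ and $1+p=\lambda^*/\rho$, so $\omega\in\mathcal P$. For $|z|=1$,

$$|\lambda_1z^{-1}+\lambda^*+\lambda_3z|=\rho\,|(1+\xi/z)(1+\eta z)|=\rho\,|C(z)|.$$

Thus a diagonal unitary conjugates our operator to $\rho J$, and the product (1) equals $\rho^K\Gamma(\omega)$. ∎

This change of gauge is also used in [BJK].

Our path is

$$\omega_t=(ts,\,t\mu,\,t^2p),\qquad 0\le t\le1 .$$

It multiplies all four roots by $t$, so it stays in $\mathcal P$. At $t=0$, the matrix (3) is the free Laplacian.

The next lemma is the known vanishing of the Lyapunov exponent on the spectrum, due to Jitomirskaya and Marx [JM]. We include the short proof.

**Lemma 3.** *For $\omega\in\mathcal P$, the function $F(E)=\int\log|E'-E|\,dN(E')$ is zero on $\Sigma$ and positive on $\mathbb R\setminus\Sigma$.*

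*Proof.* The transfer matrix of (3) is $D(x)/a(x+\alpha/2)\in SL(2,\mathbb R)$, where

$$D(x)=\begin{pmatrix}E-2\mu\cos2\pi x&-1\\ a(x+\alpha/2)^2&0\end{pmatrix},\qquad a(x)^2=C(e(x))\,C(e(-x)).$$

The matrix $D$ is entire and real on $\mathbb R$, so the Lyapunov exponent $L(y)$ of $D(\cdot+iy)$ is even and convex on $\mathbb R$. Since $C$ has no zeros in the closed disc, $\int_0^1\log|a(x+iy)|\,dx=0$ for small $y$. For such $y$, $L(y)$ is therefore also the exponent of the transfer cocycle, and the Thouless formula gives $F(E)=L(0)\ge0$. Off $\Sigma$, uniform hyperbolicity gives $L(0)>0$.

Let $Z(x)=\operatorname{diag}(1,e(-x))$. Uniformly as $\operatorname{Im}x\to+\infty$,

$$Z(x+\alpha)^{-1}D(x)Z(x)=e(-x)\left[\begin{pmatrix}-\mu&-1\\p&0\end{pmatrix}+o(1)\right].$$

The constant matrix has characteristic polynomial $X^2+\mu X+p$, so it is a strict contraction in some norm. Hence $L(y)\le2\pi y$ for large $y$.

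Suppose $E\in\Sigma$ and $L(0)>0$. By Avila's theorem and evenness, the right slope of $L$ at $0$ is at least $2\pi$. Then $L(y)\ge L(0)+2\pi y$ for all $y>0$, a contradiction. ∎

## 3. An open gap stays open along the path

Fix $\omega\in\mathcal P$. Write $H=H(\omega_t)$, and let $\Sigma_t$, $N_t$ and $F(t,E)$ be the corresponding objects. The function

$$F(t,E)=\inf_{\epsilon>0}\tfrac12\,\tau\big(\log((H-E)^2+\epsilon)\big)$$

is upper semicontinuous. It is smooth on the open set $\{(t,E):E\notin\Sigma_t\}$. There, with $G=(H-E)^{-1}$,

$$\partial_EF=-\tau(G),\qquad \partial_E^2F=-\tau(G^2)<0,\qquad \partial_tF=\tau(G\,\partial_tH).$$

Off the spectrum, $N(E)$ is locally constant jointly in the energy and the parameters. Indeed, it is the trace of a norm-continuous projection in $\mathcal A$, and nearby projections are unitarily equivalent.

**Lemma 4.** *If $t>0$, $E\in\mathbb R\setminus\Sigma_t$ and $\partial_EF(t,E)=0$, then $\partial_tF(t,E)\ge0$.*

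*Proof.* Write $H=\sum_yh_yW_y$. The coefficients $h_y=h_{-y}$ are real and supported in $\{-1,0,1\}^2\setminus\{0\}$. On the quadrant $\mathbb Z_+^2=\{x:x_1,x_2\ge0\}$, let $\chi=\frac12$ on the axes and $\chi=1$ elsewhere. Define a bounded real symmetric matrix on $\ell^2(\mathbb Z_+^2)$ by

$$B_{x,x'}=\chi(x+x')\,h_{x'-x}\cos(\pi\alpha[x,x']).$$

We claim that if $X\in\mathcal A$ commutes with $H$, then

$$(B\hat X)(x)=\chi(x)\,\widehat{HX}(x)\qquad\text{for }x\in\mathbb Z_+^2\setminus\{0\}. \tag{4}$$

Since $\tau(W_xHX)=\tau(HW_xX)$, we have, for both signs,

$$\widehat{HX}(x)=\sum_yh_y\,q^{\pm[x,y]}\,\hat X(x+y). \tag{5}$$

If $x_1,x_2\ge1$, averaging the two signs gives (4).

If $x=(m,0)$ with $m\ge1$, put $S_j=\sum_{y:\,y_2=j}h_y\hat X(x+y)$. Then (5) reads

$$\widehat{HX}(x)=q^{\mp m}S_1+S_0+q^{\pm m}S_{-1}.$$

Since $q^m\ne q^{-m}$, this forces $S_1=S_{-1}$. Hence

$$\tfrac12\widehat{HX}(x)=\cos(\pi m\alpha)S_1+\tfrac12S_0=(B\hat X)(x).$$

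The other axis is treated in the same way. This proves (4).

Let $g$ and $g'$ be the restrictions of $\hat G$ and $\widehat{G^2}$ to the quadrant. By hypothesis, $g(0)=\tau(G)=0$. Apply (4) with $HG=EG+1$ and $HG^2=EG^2+G$. We get

$$(B-E\chi)g=\Phi\,\delta_0,\qquad (B-E\chi)g'=\chi g\ \text{ away from }0,$$

where

$$\Phi=(Bg)(0)=\tfrac12ts\,g(0,1)+\tfrac12t\mu\,g(1,0)+t^2p\,g(1,1).$$

Since $g(0)=0$ and $B-E\chi$ is self-adjoint,

$$\sum_x\chi(x)|g(x)|^2=\langle g,(B-E\chi)g'\rangle=\langle(B-E\chi)g,g'\rangle=\overline\Phi\,\tau(G^2).$$

Thus $\Phi\ge0$. Finally, $t\,\partial_tH=tsT_{0,1}+t\mu T_{1,0}+2t^2pT_{1,1}$ and $\hat G(-x)=\overline{\hat G(x)}$. Therefore $t\,\partial_tF=4\operatorname{Re}\Phi\ge0$. ∎

**Proposition 5.** *If the gap $\nu$ is open at some $t_0\in(0,1]$, it is open for all $t\in[t_0,1]$.*

*Proof.* The set of $t$ at which the gap is open is an open set. For such $t$, the function $F(t,\cdot)$ is positive and strictly concave in the gap. It tends to $0$ at both edges, by Lemma 3 and upper semicontinuity. So it has a unique critical point $E^*(t)$ in the gap, which is smooth in $t$ by the implicit function theorem. By Lemma 4, the height $M(t)=F(t,E^*(t))$ satisfies $M'(t)\ge0$.

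Suppose $t_1\in(t_0,1]$ is the first value at which the gap is collapsed. Let $E_1$ be a limit point of $E^*(t)$ as $t\uparrow t_1$. Upper semicontinuity gives $F(t_1,E_1)\ge M(t_0)>0$, so $E_1\notin\Sigma_{t_1}$ by Lemma 3. Local constancy gives $N_{t_1}=\nu$ near $E_1$, a contradiction. ∎

## 4. The gap opens for small $t$

Let $J_t$ be the matrix (3) for $\omega_t$ at the phase $\theta=0$. It commutes with the reflection $n\mapsto-n$. Put $\kappa=\operatorname{sgn}(k)\,\pi(1-\nu)$, so that

$$0<|\kappa|<\pi,\qquad e^{i\kappa}=-(-1)^lq^{-K}. \tag{6}$$

For $m\in\mathbb Z$, the number

$$d_m=2\cos(\kappa+2\pi m\alpha)-2\cos\kappa=-4\sin(\pi m\alpha)\sin(\kappa+\pi m\alpha)$$

vanishes exactly when $m\in\{0,K\}$. Define

$$\gamma=\gamma(\omega)=\Gamma(\omega)\Big/\prod_{j=1}^{K-1}(-d_j). \tag{7}$$

In this section, implied constants depend only on $\omega$, $\alpha$ and $\nu$. We need only $K$ steps of perturbation theory, which is why no arithmetic condition on $\alpha$ appears.

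**Lemma 6.** *For small $t>0$ there are $E_t\in\mathbb R$ and a sequence $\psi$ with $\psi_{-n}=\overline{\psi_n}$ such that, uniformly in $n$,*

$$\psi_n=e^{in\kappa}+O(t),\qquad ((J_t-E_t)\psi)_n=\gamma t^Ke^{-in\kappa}+O(t^{K+1}).$$

*Proof.* Take $\psi_n=e^{in\kappa}f(q^{2n})$, with $f$ a Laurent polynomial with real coefficients. Then $(J_t\psi)_n=e^{in\kappa}(\mathcal Lf)(q^{2n})$, where

$$\mathcal Lf(z)=e^{i\kappa}A(qz)f(q^2z)+e^{-i\kappa}A(z/q)f(z/q^2)+t\mu(z+z^{-1})f(z)$$

and $A(z)=\sqrt{C(tz)}\sqrt{C(t/z)}$. Expand $\mathcal L=\sum_jt^j\mathcal L_j$; the series converges for $|z|=1$ and small $t$.

Let $V_j$ be the real span of $z^{-j},\dots,z^j$. The coefficient of $t^j$ in $A$ lies in $V_j$. A monomial $z^r$ of $A$ contributes the map

$$z^m\mapsto2\cos\big(\kappa+\pi(r+2m)\alpha\big)z^{m+r}.$$

Hence $\mathcal L_jV_m\subset V_{m+j}$ and $(\mathcal L_0-2\cos\kappa)z^m=d_mz^m$.

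Set $f=1+\sum_{j=1}^Kt^jf_j$ and $E_t=2\cos\kappa+\sum_{j=1}^Kt^jE^{(j)}$, with $f_j\in V_j$ and $E^{(j)}\in\mathbb R$ chosen successively as follows. The coefficient of $t^j$ in $(\mathcal L-E_t)f$ is

$$(\mathcal L_0-2\cos\kappa)f_j-E^{(j)}+(\text{an element of }V_j\text{ fixed by earlier steps}).$$

Choose $E^{(j)}$ to cancel the constant term, and $f_j$ to cancel every term $z^m$ with $m\ne0,K$. Only the term $z^K$ at step $j=K$ survives. So for some real $\gamma'$,

$$(\mathcal L-E_t)f=\gamma't^Kz^K+O(t^{K+1}). \tag{8}$$

By (6), $e^{in\kappa}q^{2nK}=e^{-in\kappa}$. It remains to show that $\gamma'=\gamma$.

Every monomial $t^jz^m$ in the series above has $m\le j$. Keeping only those with $m=j$ therefore respects products. With $y=tz$, it turns $f$ into a polynomial $\phi(y)$ with $\phi(0)=1$, and turns (8) into

$$e^{i\kappa}\sqrt{C(qy)}\,\phi(q^2y)+e^{-i\kappa}\sqrt{C(y/q)}\,\phi(y/q^2)+(\mu y-2\cos\kappa)\phi(y)\equiv\gamma'y^K \pmod{y^{K+1}}.$$

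There is a formal power series $S$ with $S(0)=1$ and

$$S(qy)/S(y/q)=\sqrt{(1+\xi y)/(1+\eta y)}.$$

To find it, take logarithms and divide the $j$th coefficient by $q^j-q^{-j}\ne0$. Write $\phi=Sb$, with $b=\sum b_jy^j$ and $b_0=1$. Dividing by $S(y)$ removes the square roots:

$$e^{i\kappa}(1+\xi qy)\,b(q^2y)+e^{-i\kappa}(1+\eta y/q)\,b(y/q^2)+(\mu y-2\cos\kappa)\,b(y)\equiv\gamma'y^K .$$

Comparing coefficients of $y^j$ for $1\le j\le K$ gives

$$d_jb_j+\big(\mu+e^{i\kappa}\xi q^{2j-1}+e^{-i\kappa}\eta q^{1-2j}\big)b_{j-1}=\gamma'\delta_{j,K}.$$

By (6), the bracket is the $j$th factor of $\Gamma$. Solving for $b_1,\dots,b_{K-1}$ and using $d_K=0$ gives $\gamma'=\gamma$. ∎

**Proposition 7.** *Suppose $\gamma\ne0$. For all small $t>0$:*

*(a) $N_t(E)=\nu$ whenever $|E-E_t|<t^{K+1}$, so the gap $\nu$ is open;*

*(b) $\langle\delta_0,(J_t-E_t)^{-1}\delta_0\rangle$ has the sign of $\gamma$.*

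Part (b) is needed only to prove collapse.

*Proof.* Put $\varepsilon=\gamma t^K$ and let $|E-E_t|<t^{K+1}$. By Lemma 6, the sequence $R=(J_t-E)\psi$ satisfies $R_n=\varepsilon(\overline{\psi_n}+O(t))$.

For a real sequence $u$, consider the Wronskian $w_n=a_n(u_n\psi_{n+1}-u_{n+1}\psi_n)$. Direct computation gives

$$w_n-w_{n-1}=u_nR_n-\psi_n\,((J_t-E)u)_n, \tag{9}$$

$$\operatorname{Im}(w_{n-1}\overline{\psi_n})=u_n\,a_{n-1}\operatorname{Im}(\psi_n\overline{\psi_{n-1}})=u_n(\sin\kappa+O(t)). \tag{10}$$

Define

$$Q_n=\frac{\operatorname{Im}(w_n^2)}{2\varepsilon\sin\kappa}.$$

Wherever $((J_t-E)u)_n=0$, (9) gives $w_n^2-w_{n-1}^2=2u_nR_nw_{n-1}+u_n^2R_n^2$. Using (10) and $w_{n-1}=O(|u_{n-1}|+|u_n|)$, we obtain

$$Q_n-Q_{n-1}=u_n^2+O(t)\,(u_n^2+u_{n-1}^2). \tag{11}$$

(a) Let $u$ solve $J_tu=Eu$ with $u_0=0$ and $u_1=1$. Then $w_0$ is real, so $Q_0=0$. Summing (11) gives

$$Q_n=(1+O(t))\sum_{j=1}^nu_j^2>0\qquad(n\ge1).$$

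Hence the $w_n$ with $n\ge1$ lie in the union of two opposite open quadrants. By (9) and (10), $|w_n-w_{n-1}|=O(t)|w_{n-1}|$, so they all lie in the same quadrant.

It follows that $w_{n-1}\overline{\psi_n}$ has an argument equal to $-n\kappa+O(1)$, with increments $-\kappa+O(t)$. This argument moves monotonically, in steps smaller than $\pi$. By (10), $u$ changes sign once each time the argument passes a multiple of $\pi$. The sign changes of $u$ thus have density $|\kappa|/\pi=1-\nu$.

By Sturm oscillation, the number of sign changes in $u_1,\dots,u_{n+1}$ is the number of eigenvalues of $J_t|_{[1,n]}$ above $E$. So this density is also $1-N_t(E)$, which proves (a).

(b) By (a), $E=E_t$ is outside the spectrum. Let $u=(J_t-E)^{-1}\delta_0$, which is real, even and square summable. By symmetry $w_{-1}=-\overline{w_0}$, so (9) gives $2\operatorname{Re}w_0=u_0R_0-\psi_0$. Also $\operatorname{Im}w_0=u_0(\sin\kappa+O(t))$. Therefore

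$$2Q_0=(1+O(t))\,u_0^2-(1+O(t))\,u_0/\varepsilon .$$

Since $Q_n\to0$, summing (11) over $n\ge1$ gives

$$-2Q_0=2\sum_{n\ge1}u_n^2+O(t)\|u\|^2 .$$

Adding the two identities yields $u_0/\varepsilon=(1+O(t))\|u\|^2>0$. ∎

The quadratic form $Q_n$ plays the role of the averaging step of Moser and Pöschel [MP].

## 5. Proof of Theorem 2

**Open gaps.** Suppose $\Gamma(\omega)\ne0$. By Proposition 7(a), the gap $\nu$ of $H(\omega_t)$ is open for all small $t>0$. By Proposition 5, it is open for all $t\in(0,1]$. This completes the proof of the dry Ten Martini statement outside the set (2).

**Collapsed gaps.** Let $\mathcal O\subset\mathcal P$ be the open set where the gap $\nu$ is open. For $\omega\in\mathcal O$ and $E$ in that gap, let $u=(J-E)^{-1}\delta_0$ at the phase $\theta=0$.

The sequence $u$ is even. If $u_0=0$, then $\operatorname{sgn}(n)u_n$ would be an $\ell^2$ eigenvector of $J$ with eigenvalue $E$, which is impossible. So $u_0$ has a constant sign $\sigma(\omega)$ throughout the gap. By continuity of the resolvent, $\sigma$ is locally constant on $\mathcal O$.

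If $\Gamma(\omega)\ne0$, the whole path $\{\omega_t:0<t\le1\}$ lies in $\mathcal O$. Proposition 7(b) then gives $\sigma(\omega)=\operatorname{sgn}\gamma(\omega)$. The denominator in (7) does not depend on $\omega$. Hence every point of $\mathcal O$ has a neighbourhood on which $\Gamma$ does not take both signs.

It remains to check that $\Gamma$ takes both signs near each of its zeros. Let $\Gamma(s,\mu,p)=0$. As a polynomial in its second variable, $\Gamma$ is real and has the roots

$$(-1)^l(\xi q^r+\eta q^{-r}),\qquad r=1-K,\,3-K,\dots,K-1 .$$

- If $\xi,\eta$ are real and distinct, only the root with $r=0$ can be real. So $\mu$ is a simple root, and $\Gamma$ changes sign there.
- Otherwise $\xi=\overline\eta=|\xi|e^{i\varphi}$, and the roots are the real numbers $2(-1)^l|\xi|\cos(\varphi+\pi r\alpha)$. Since $\alpha$ is irrational, an arbitrarily small change of $\xi$, keeping $\eta=\overline\xi$, makes them distinct. One of these simple roots is close to $\mu$, and $\Gamma$ changes sign there.

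So no zero of $\Gamma$ lies in $\mathcal O$. This proves Theorem 2, and with it Theorem 1. ∎

**Remarks.**

1. There is an independent check of the collapse criterion. For $s=\mu=0$ and $p\ne0$, the operator $H(\omega)=T_{-1,1}+pT_{1,1}$ has the density of states of an almost Mathieu operator of frequency $2\alpha$. Its gaps can therefore carry only labels with $k$ even. Here $\eta=-\xi$, and indeed $\Gamma=0$ exactly when $k$ is odd.

2. Theorem 2 also covers the anisotropic self-dual region, where $\lambda_1+\lambda_3>\max(1,\lambda_2)$ and, say, $\lambda_1>\lambda_3$. There $H_\lambda=\lambda_1H(\omega)$ with $\omega=(\lambda_2,1,\lambda_3)/\lambda_1\in\mathcal P$.

3. The collapsed gaps are a quasi-periodic analogue of coexistence for the Whittaker–Hill equation, whose gap asymptotics contain a similar product [DM].
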